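\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{Interior hot spots in Euclidean simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The `Hot Spots' conjecture of J. Rauch is true for triangles, and a version of it is true for the alcoves of affine Weyl groups. We show that it is false for simplices. In every sufficiently large dimension there is an open set of simplices for which the first non-zero Neumann eigenvalue is simple and a corresponding eigenfunction attains its maximum only in the interior.
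\end{abstract}

\section{Introduction}

The first non-constant Neumann eigenfunction of the interval $(0,1)$ is $\cos\pi x$, whose extreme values are taken at the end points. The `Hot Spots' conjecture (see \cite{BB}) asks for the same behaviour in higher dimensions: an eigenfunction for the first non-zero Neumann eigenvalue should attain its maximum and its minimum on the boundary.

The interval is the simplest alcove. Doumerc and Moriarty \cite{DM} observed that a version of the conjecture holds for every alcove, because the basic real Neumann eigenfunctions are sums
\[
\sum_{w\in W}\cos 2\pi\langle x,wp\rangle ,
\]
and these are largest at the vertex $0$. The alcove of an irreducible affine Weyl group is a simplex. In the plane the reflection group is not needed, since Judge and Mondal \cite{JM} proved the conjecture for all triangles (see also \cite{CGY}). The purpose of this paper is to decide whether it holds for simplices of all dimensions.

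\begin{thm}\label{main}
For every sufficiently large $d$ there is a simplex $S\subset\R^d$ whose first non-zero Neumann eigenvalue is simple, and has an eigenfunction $u$ with
\[
\max_{S}u>\max_{\pa S}u .
\]
\end{thm}

We recall what is known for other domains. In the plane the conjecture fails for some domains with holes \cite{BuW}, and it has recently been proved for smooth simply connected domains \cite{OAI}; see \cite{DJY} for the maximum modulus on convex domains. In higher dimensions it holds for analogues of lip domains \cite{KR}. It fails for some starlike domains in $\R^3$ \cite{AB}, and the largest possible failure over all domains is found in \cite{DHT}.

The closest result to ours is that of de Dios Pont \cite{dDP}, who found convex counterexamples in all large dimensions. We take three ideas from his work: passing to log-concave measures, attaching `wings' of small mass in which the drift is strong, and using the heat equation that appears in a high-dimensional limit. His examples rest on a ball of high dimension and on the freedom to prescribe a convex potential. Neither is available in a simplex, which has only $d+1$ facets.

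The construction is as follows. A thin simplex behaves like its projection to $\R^3$, weighted by the volume of the fibres. We place the vertices so that nearly all of this weight lies in a cone. There the eigenfunction is close to a sum of two Laguerre functions, positive near the apex and negative far from it. Beneath the cone lies a wide wing, in which depth plays the role of time in a heat equation. The eigenfunction first increases with depth and then becomes negative, so its maximum lies in the wing.

The maximum must also be interior in all the thin directions, and in these the eigenfunction is constant up to exponentially small errors. To break the tie we arrange for one facet to pass near the maximum without containing it. Rotating this facet through an exponentially small angle makes the centre of the fibre strictly hotter than its boundary.

The proof gives no explicit dimension, and the case of tetrahedra remains open. The interior extremum in our examples is the one of smaller modulus, so we also leave open whether $|u|$ is always largest on the boundary of a simplex.

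Section \ref{setting} describes the simplex. Section \ref{results} contains background, the three propositions that give Theorem \ref{main}, and an application. The propositions are proved in section \ref{proofs}, and two background lemmas in the appendix.

\section{The geometric setting}\label{setting}

\subsection{Log-concave measures}
Brownian motion always has generator $\Delta$. Let $\pi$ be a log-concave probability measure with density $e^{-V}$. The Dirichlet form $\int|\nabla f|^2d\pi$ defines the operator $L=\Delta-\nabla V\cdot\nabla$, with reflection at the boundary of the support, and the semigroup $P_t=e^{tL}$. We write $\mu(\pi)$ for the bottom of the spectrum of $-L$ on functions of mean zero. An eigenfunction for $\mu(\pi)$ is called a \emph{first eigenfunction}. For the uniform measure on a convex body, $L$ is the Neumann Laplacian.

\subsection{A cone}\label{cone}
Write points of $\R^3$ as $(x,s)$ with $x=(x_1,x_2)$. In the $x$-plane we also use the coordinates $y,z$ along the orthonormal vectors
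\[
e_y=(-\tfrac45,\tfrac35),\qquad e_z=(\tfrac35,\tfrac45).
\]
The parameters of the construction are a basis $q_1,q_2$ of $\R^2$ close to the standard basis, a number $b\ge1$, and a small number $\tau>0$. Let $\ell_1,\ell_2$ be the dual basis, let $\cV=\{\ell_1\ge0,\ \ell_2\ge0\}$, and let $\pr$ be the nearest point projection of $\R^2$ onto $\cV$. On the cone $\cC=\{x\in\cV,\ s\ge\tau y\}$ define a probability measure
\begin{equation}\label{pi}
\pi(dx\,ds)\propto \ell_1\ell_2\,e^{-\ell_1-\ell_2-b(s-\tau y)}\,dx\,ds .
\end{equation}
The plane $s=\tau y$ is called the \emph{wall}. Orthonormal coordinates adapted to it are $z$ and
\[
y'=\frac{y+\tau s}{\sqrt{1+\tau^2}},\qquad s'=\frac{s-\tau y}{\sqrt{1+\tau^2}} .
\]
The vectors $\bar q_i=(q_i,\tau y(q_i))$ lie in the wall. If the $E_i$ are independent standard exponential variables, $\pi$ is the law of
\[
(E_1+E_2)\bar q_1+(E_3+E_4)\bar q_2+E_5e_s/b .
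\]
We always assume that $|\bar q_i|\le1.01$.

\subsection{A polytope and a simplex}
For a large integer $N$ put $n=N+4$, $\delta=N^{2/3}$, $w=N^{9/10}$ and $h=z+\delta$. Define $N+7$ points of $\R^3$ by
\begin{gather*}
k_1=\dots=k_N=0,\qquad k_{N+1}=k_{N+2}=N\bar q_1,\qquad k_{N+3}=k_{N+4}=N\bar q_2,\\
p_\pm=\pm w\,e_{y'}-\delta e_z,\qquad p_0=(N/b)e_s-\delta e_z .
\end{gather*}
All but $p_0$ lie in the wall, and $p_\pm,p_0$ lie in the plane $h=0$. Let $\pi_N$ be the law of a convex combination of these points with uniformly distributed coefficients.

Let $\Sigma=\{\xi\in\R^n:\sum\xi_i=0,\ \xi_i\ge-1/n\}$ be the regular simplex, with vertices $\xi^1,\dots,\xi^n$. We identify its span with $\R^{n-1}$. For $\ep>0$ and $g\ge0$ let $S(\ep,g)\subset\R^3\times\R^{n-1}$ be the simplex with vertices
\[
(p_\pm,0),\qquad(p_0,0),\qquad\big(k_i+g\,h(k_i)e_{s'},\ \ep\,h(k_i)\xi^i\big)\quad(1\le i\le n).
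\]
It has dimension $N+6$ and is the image of $S(\ep,0)$ under the shear $s'\mapsto s'+gh$. The uniform measure on $S(\ep,0)$ projects to $\pi_N$, which is therefore log-concave. We write $\omega$ for the coordinate in $\R^{n-1}$, and define the \emph{wing}
\[
\cW=\{-\delta<z<0,\ \ s'\ge0,\ \ |y'|+s'<w|z|/\delta\}.
\]

\begin{lem}\label{wing}
For large $N$, the part of $S(\ep,0)$ over $\cW$ is $\{\omega\in\ep h\Sigma\}$, and it does not meet the facets opposite $p_\pm$. In particular $\pi_N$ has density proportional to $h^{n-1}$ on $\cW$.
\end{lem}
\begin{proof}
Let $c_1,\dots,c_n,c_0,c_\pm$ be the barycentric coordinates of a point over $\cW$. Then $c_0=s'/s'(p_0)\ge0$, and $\omega\in\ep h\Sigma$ if and only if $c_1,\dots,c_n\ge0$. In that case put $\sigma=\sum c_iz(k_i)\ge0$. Since $\sum c_ih(k_i)=h$ and $|y'(k_i)|\le Cz(k_i)$,
\[
c_++c_-=(|z|+\sigma)/\delta-c_0,\qquad w|c_+-c_-|\le|y'|+\tau s'+C\sigma .
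\]
As $w/\delta\to\infty$ and $w/N\to0$, it follows that $c_\pm>0$.
\end{proof}

\section{Background and main results}\label{results}

\subsection{Stability of eigenfunctions}

\begin{lem}\label{stab}
(i) Let $\pi$ be log-concave and give mass at least $1/2$ to the ball $|x|\le R$. If $f$ has norm one and lies in the spectral subspace of $-L$ for $[0,\mu]$, then on the support of $\pi$
\[
|f(x)|+|\nabla f(x)|\le2(1+\sqrt\mu)\,e^{\sqrt\mu(|x|+R)} .
\]
(ii) Let $\pi_j\to\pi$ weakly be log-concave measures with densities, and suppose that $\sup_j\int e^{\beta|x|}d\pi_j<\infty$. Suppose that $\mu(\pi)<\beta^2/4$ is a simple eigenvalue. Then $\mu(\pi_j)\to\mu(\pi)$, and for large $j$ it is a simple eigenvalue, uniformly separated from the rest of the spectrum. With suitable signs, the normalised first eigenfunctions converge locally uniformly.

(iii) The conclusions of (ii) also hold if $\pi=\pi_N$ and $\pi_j$ is uniform on $S(\ep_j,0)$, where $\ep_j\to0$.
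\end{lem}

Write $v_i$ for the $N+7$ points defining $\pi_N$. Then $\pi_N$ is the law of $\sum E_iv_i/\sum E_i$, so $\pi_N\to\pi$. The ratios $E_i/\sum E_j$ are independent of $\sum E_j$, so Jensen's inequality gives
\[
\int e^{0.97|\cdot|}\,d\pi_N\le\EE\exp\Big(0.97\sum E_i|v_i|/N\Big)\le C
\]
for large $N$, with an absolute constant $C$. The same bound holds for $\pi$. Hence there is an absolute constant $C_0$ such that every normalised eigenfunction $U$ of $\pi$ or $\pi_N$ with eigenvalue at most $0.23$ satisfies
\begin{equation}\label{growth}
|U|+|\nabla U|\le C_0\,e^{0.48|(x,s)|}.
\end{equation}

\subsection{Symmetric functions on the regular simplex}
Call a function on $\Sigma$ \emph{symmetric} if it is invariant under permutations of the coordinates. Let $\kappa_1^2$ be the first non-zero Neumann eigenvalue of $\Sigma$, and $\kappa^2$ the first non-zero one with a symmetric eigenfunction. Let $Y$ be the projection of $Q(\xi)=|\xi|^2$ on the $\kappa^2$-eigenspace.

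\begin{lem}\label{regular}
(i) $\kappa\le C_*\kappa_1$, where $C_*\ge1$ does not depend on $n$.

(ii) $Y(\xi)>Y(0)$ for every $\xi\in\Sigma\setminus\{0\}$.
\end{lem}

\subsection{Main results}
The first proposition concerns the limit $N=\infty$.

\begin{defn}\label{cont}
Let $U$ be a normalised first eigenfunction of \eqref{pi}, with eigenvalue $\mu$. A \textbf{continuation} of $U$ is a locally Lipschitz function $\hat U$ on $\{z\ge0,\ s'\ge0\}$ such that $|\hat U|+|\nabla\hat U|\le C_0e^{|(x,s)|}$ and
\[
\hat U(x,s)=U(\pr x,s)\qquad\text{whenever }s\ge\tau|x| .
\]
Let $\Psi$ be the restriction of $\hat U$ to $z=0$. The \textbf{heat extension} of $\hat U$ is the continuous function $H$ on $\{(y,s,\zeta):s'\ge0,\ \zeta\in\R\}$ given by
\[
H(\cdot,\zeta)=\hat U|_{z=\zeta}\quad(\zeta\ge0),\qquad H(\cdot,-t)=e^{\mu t}e^{t\Delta}\Psi\quad(t>0),
\]
where $\Delta$ is the Neumann Laplacian of the half-plane $s'\ge0$.
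\end{defn}

The \emph{foot} of a point is its orthogonal projection on the wall.

\begin{prop}\label{limit}
The parameters $q_1,q_2,b,\tau$ can be chosen so that $\mu(\pi)<0.23$ is a simple eigenvalue and the following holds. There are a normalised first eigenfunction $U$ and a box
\[
\cB=\{|y|\le T,\ |\zeta|\le T,\ \tau y\le s\le s_1\}
\]
such that, for the heat extension $H$ of any continuation of $U$:

(i) $H<0$ on every face of $\cB$ other than the wall, and $\max_\cB H>0$;

(ii) at each maximum point of $H$ in $\cB$ we have $\zeta<0$ and $s'>0$, and $\pa_{s'}^2H>0$ at its foot.
\end{prop}

The parameters are fixed in this way in the next two propositions.

\begin{prop}\label{poly}
There are constants $\rho_0,\rho_1,\eta>0$ such that, for all large $N$, the eigenvalue $\mu(\pi_N)$ is simple and has an eigenfunction $U_N$ with the following property. Every maximum point of $U_N$ satisfies
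\[
|y'|\le\rho_1,\qquad\rho_0\le s'\le\rho_1,\qquad\rho_0\le-z\delta/n\le\rho_1,
\]
and $h\,\pa_{s'}^2U_N-\pa_zU_N>0$ at all points of the wall within distance $\eta$ of its foot.
\end{prop}

\begin{prop}\label{thin}
Let $N$ be large, and put $\alpha=\kappa/(\ep\delta)$ and $g=e^{-2\rho_1\alpha}$. For all small $\ep$, the first non-zero Neumann eigenvalue of $S(\ep,g)$ is simple, and it has an eigenfunction whose maximum is attained only in the interior.
\end{prop}

Theorem \ref{main} is Proposition \ref{thin} with $N=d-6$.

\subsection{An application}

\begin{cor}
The simplices with the property in Theorem \ref{main} form an open set. Let $S$ be one of them, and let $p_t$ be the transition density of reflecting Brownian motion in $S$. If $u(x)>0$ then, for all large $t$, the function $p_t(x,\cdot)$ attains its maximum only in the interior of $S$.
\end{cor}
\begin{proof}
Openness follows from Lemma \ref{stab}(ii). If $u$ is normalised and has eigenvalue $\mu$, then $e^{\mu t}(|S|\,p_t(x,\cdot)-1)\to u(x)u$ uniformly on $S$.
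\end{proof}

\section{Proofs}\label{proofs}

\subsection{Proposition \ref{limit}}

We begin with the standard basis and $\tau=0$, where $\pi$ is a product measure, and then perturb. Constant factors in eigenfunctions play no role and are ignored. Below, $G_t$ and $G_t'$ are independent centred Gaussian variables of variance $2t$.

\step{Step 1: the quadrant.}
Put
\[
\psi(x)=(1-x/3)e^{x/3},\qquad\chi(x)=-\psi'(x)=xe^{x/3}/9 .
\]
Then $\psi''+(1/x-1)\psi'=-\frac29\psi$. As $\psi$ is monotone, it is the first eigenfunction of $xe^{-x}dx$. The measure $be^{-bs}ds$ has spectral gap $b^2/4>2/9$. So $\mu(\pi)=2/9$ is an isolated eigenvalue, with eigenspace spanned by $\psi(x_1)$ and $\psi(x_2)$. For $a$ near $1$ define
\[
U_0=\tfrac{5a}4\,\psi(x_1)+\tfrac53\,\psi(x_2),\qquad f=\pa_yU_0=a\chi(x_1)-\chi(x_2).
\]
Let $\Psi_0(y)=U_0(\pr(ye_y))$. Then $\Psi_0'(y)=f(\pr(ye_y))$, which equals $-\chi(3y/5)$ for $y>0$ and $a\chi(4|y|/5)$ for $y<0$. Thus $\Psi_0$ is strictly concave. The heat extension of $U_0\circ\pr$ does not depend on $s$. We denote it by $H_0(y,\zeta)$, so that
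\[
H_0(y,-t)=e^{2t/9}\,\EE\,\Psi_0(y+G_t).
\]

We have $\psi\le1-x^2/18$, and $|\pr x|\ge c|x|$ when $z\ge0$. Hence there is $T$ such that $H_0<0$ outside the interior of $\cK=[-T,T]^2$. For $\zeta\ge0$ we have $H_0\le U_0(0)$, while
\[
\frac d{dt}\Big|_{t=0+}H_0(0,-t)=\frac29U_0(0)-\frac1{18}\Big(\frac{4a}5+\frac35\Big)>0 .
\]
So the set $\cM$ of maximum points of $H_0$ is a compact subset of $\{\zeta<0\}$.

If $a=1$ then $\EE\Psi_0'(G_t)>0$ for all $t>0$, because $\chi$ is increasing. By concavity, $\cM\subset\{y>0\}$ in this case. The set $\cM$ depends upper semicontinuously on $a$. We may therefore fix $a<1$ so close to $1$ that
\begin{equation}\label{bias}
a\,\PP(y+G_t>0)>\PP(y+G_t<0)\qquad\text{for all }(y,-t)\in\cM .
\end{equation}
Since $a<1$, the mean $\bar f=\int f\,d\pi$ is negative. These two inequalities will make $H$ first increase, and then decrease, as we move away from the wall.

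\step{Step 2: the choice of $b$.}
Let $\theta$ be the smaller root of $\theta^2-b\theta+2/9=0$. Let $\sigma_s$ be the hitting time of $0$ for a Brownian motion with drift $-(b-2\theta)$ started at $s$. With $P_r$ the semigroup of $x_1x_2e^{-x_1-x_2}dx$, define
\begin{align*}
D_0(x,s)&=\EE\,[P_{\sigma_s}f(x)],\\
m(y,t)&=\int_0^\infty\frac{s\,e^{-s^2/4t}}{2\sqrt\pi\,t^{3/2}}\;\EE\,\big[(e^{\theta s}D_0-f)\big(\pr((y+G_t)e_y),s\big)\big]\,ds .
\end{align*}
We claim that $m(y,t)>0$ for all $(y,-t)\in\cM$ if $b$ is large.

Each coordinate $X$ of the diffusion of $P_r$ is a two-dimensional Bessel process with an added drift $-1$. Hence $|\EE_x\chi(X_r)-\chi(x)|\le C\sqrt r\,e^x$ for all $r$. As $r\to0$, the quotient $(\EE_x\chi(X_r)-\chi(x))/\sqrt r$ tends to $0$ if $x>0$ and to $\sqrt\pi/9$ if $x=0$. As $b\to\infty$ we have $b\sigma_s\to s$ in $L^1$ and $\theta=O(1/b)$. Therefore
\[
\sqrt b\,(e^{\theta s}D_0-f)(x,s)\longrightarrow\frac{\sqrt{\pi s}}9\times
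\begin{cases}a&\text{if }x_1=0<x_2,\\-1&\text{if }x_2=0<x_1,\end{cases}
\]
and the left side is dominated by $Ce^{|x|+s}$. The point $\pr(ye_y)$ is of the first kind if $y>0$ and of the second if $y<0$. So $\sqrt b\,m$ converges locally uniformly to a positive function of $t$ times the difference of the two sides of \eqref{bias}. This proves the claim, and we fix $b$.

\step{Step 3: making the eigenvalue simple.}
Keep $\tau=0$ and vary the basis. In the coordinates $\ell_1,\ell_2$ the measure does not change, and the $x$-part of the Dirichlet form becomes $\int\langle A\nabla u,\nabla u\rangle d\pi$. Here $A$ can be any symmetric matrix near the identity.

Take $A=I+tA'$. On the eigenspace of Step 1, the first order perturbation matrix has diagonal entries $A'_{ii}\int\chi^2$ and off-diagonal entry $A'_{12}(\int\chi)^2$. We choose $A'$ so that this matrix is minus the projection on $U_0$. For small $t>0$ the first eigenvalue is then simple, and its eigenfunction tends to $U_0$ as $t\to0$ \cite{Kato}. By Lemma \ref{stab}, simplicity persists for small $\tau>0$.

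We thus obtain a sequence of bases tending to the standard one, and numbers $\tau_j\downarrow0$, for which the first eigenvalues $\mu_j\to2/9$ are simple and the first eigenfunctions $U_j$ tend to $U_0$ locally uniformly. We show that every large $j$ will do.

\step{Step 4: the derivative in $s$.}
The operator of \eqref{pi} is $L=L_j+\pa_s^2-b\pa_s$, where $L_j$ acts on $x$ only. Let $\theta_j$ be the smaller root of $\theta^2-b\theta+\mu_j=0$, and put
\[
D_j=\tau_j^{-1}e^{-\theta_js}\,\pa_sU_j,\qquad\tilde L=L_j+\pa_s^2-(b-2\theta_j)\pa_s .
\]
Then $\tilde LD_j=0$. By the Neumann condition, $D_j=e^{-\theta_js}\pa_yU_j$ on the wall.

We use the following comparison principle on $\cC\cap\{s>R\}$, where $R\ge-\infty$. Suppose that $\Phi$ is bounded below, that $\tilde L\Phi\le0$, and that $\pm D_j<\Phi$ on the lower boundary $s=\max(R,\tau_jy)$. Then $\pm D_j\le\Phi$ throughout.

To see this, put $v=e^{\theta_js}(\pm D_j-\Phi)_+$. It is a subsolution of $L+\mu_j$ which vanishes near the lower boundary. By \eqref{growth} it is locally bounded and lies in $L^2(\pi)$. For any cut-off function $\phi$,
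\[
\frac{b^2}4\int\phi^2v^2d\pi\le\int|\nabla(\phi v)|^2d\pi\le\mu_j\int\phi^2v^2d\pi+\int|\nabla\phi|^2v^2d\pi ,
\]
where the first inequality is Hardy's in the variable $s$. The density of $\pi$ vanishes linearly on the sides $\ell_i=0$. So we can let $\phi\to1$ with the last term tending to $0$, using logarithmic cut-offs at the sides. As $b^2/4>\mu_j$, we get $v=0$.

For $\beta\in\{0.6,\,0.7\}$ let $W_\beta=\exp(\beta\sqrt{1+|x|^2})$. Since $x\cdot\nabla\log(\ell_1\ell_2)=2$ and $\ell_1+\ell_2\ge(1-o(1))|x|$ on $\cV$, there are $c_1,c_2>0$ such that $L_jW_\beta\le-c_1(W_\beta-c_2)$ for large $j$. Choose $\gamma>0$ with $\gamma^2+(b-2\theta_j)\gamma=c_1$. Then
\[
\Phi_\beta=e^{-\gamma s}(W_\beta-c_2)+3c_2
\]
satisfies $\tilde L\Phi_\beta\le0$, and $\Phi_\beta\ge c_2$ on $\cC$ for large $j$. By \eqref{growth}, $|D_j|<C\Phi_{0.6}$ on the wall. Therefore
\begin{equation}\label{Dbound}
|D_j|\le C\Phi_{0.6}\le C'e^{0.65|x|}\qquad\text{on }\cC .
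\end{equation}

The $D_j$ are locally equicontinuous in $\{s>0\}$, up to the sides. This follows from De Giorgi's theorem \cite{GT}, since $\ell_1\ell_2$ is the weight of functions on $\R^2\times\R^2$ that are radial in each factor. Away from the sides, Schauder estimates show that the boundary values of $D_j$ on the wall converge to $f$, and give equicontinuity up to the wall. So every subsequential limit solves the limiting equation, has boundary values $f$, and obeys \eqref{Dbound}. By optional stopping it equals $D_0$; uniform integrability comes from the bound on $L_jW_{0.7}$. Thus $D_j\to D_0$ locally uniformly in $\{s>0\}$.

Next we show that for each $\nu>0$ there is $R>0$ such that, for large $j$,
\begin{equation}\label{far}
D_j(x,s)\le\tfrac12\bar f+\nu e^{|x|}\qquad\text{on }\cC\cap\{s\ge R\}.
\end{equation}
Take $\Phi(x,s)=\frac12\bar f+\nu'\Phi_{0.7}(x,s-R)$, with $\nu'$ a small multiple of $\nu$. By \eqref{Dbound}, $D_j<\Phi$ on the part of the lower boundary where $|x|$ exceeds a constant depending only on $\nu$. On the remaining part, $s=R$. As $R\to\infty$ we have $D_0(x,R)\to\bar f<0$ locally uniformly. So $D_j<\Phi$ there too, if first $R$ and then $j$ is large. The comparison principle gives \eqref{far}.

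\step{Step 5: the heat extension.}
Let $\Psi_j$ and $H_j$ come from arbitrary continuations of $U_j$. All estimates below are uniform in this choice. We have $H_j\to H_0$ locally uniformly. Outside the thin sector $\tau_jy\le s\le\tau_j|y|$,
\begin{equation}\label{dPsi}
\pa_s\Psi_j(y,s)=\tau_je^{\theta_js}D_j(\pr(ye_y),s).
\end{equation}

\emph{Near the wall.} The function $\pa_{s'}H_j(\cdot,-t)$ is obtained by applying $e^{\mu_jt}$ times the Dirichlet heat semigroup to
\[
\pa_{s'}\Psi_j=(\pa_s\Psi_j-\tau_j\pa_y\Psi_j)/\sqrt{1+\tau_j^2}.
\]
Divide by $\tau_j$ and differentiate in $s'$ at the wall. The thin sector contributes $O(\tau_j)$, because its width and the kernel on it are both $O(\tau_j|y|)$. Elsewhere we use \eqref{dPsi}, \eqref{Dbound}, and the weak convergence $\pa_y\Psi_j\to\Psi_0'=f\circ\pr$. We find that, locally uniformly for $t>0$,
\begin{equation}\label{near}
\tau_j^{-1}\,\pa_{s'}^2H_j\big|_{s'=0,\ \zeta=-t}\longrightarrow e^{2t/9}\,m(y',t).
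\end{equation}

\emph{Far from the wall.} We claim that there are $R',c>0$ such that, for large $j$,
\begin{equation}\label{decr}
\pa_sH_j\le-c\,\tau_j\qquad\text{for }(y,\zeta)\in\cK\text{ and }s\ge R' .
\end{equation}
For $\zeta\ge0$ this is \eqref{far} with $\nu$ small. For $\zeta=-t$, extend $\Psi_j$ evenly across the wall, so that
\[
\pa_sH_j=e^{\mu_jt}\,\EE\,\pa_s\Psi_j(y+G_t,s+G_t').
\]
Consider the event $s+G_t'\ge\max(R,\tau_j|y+G_t|)$. By \eqref{dPsi} and \eqref{far}, with $\nu$ small in terms of $T$, it contributes at most $-c\tau_je^{\theta_js}$ when $s$ is large.

The complementary event contributes $O(\tau_je^{-cs^2})$. Indeed, outside the thin sector and its reflection we have $|\pa_s\Psi_j|\le C\tau_je^{C(|y|+|s|)}$ by \eqref{Dbound}. Inside them the derivative is at most $Ce^{C|y|}$, and their width is $O(\tau_j|y|)$. This proves \eqref{decr}.

\emph{Conclusion.} Fix a large $j$. For $s\le R'$ the function $H_j$ is uniformly close to $H_0$. With \eqref{decr}, this shows that $H_j<0$ whenever $(y,\zeta)\in\pa\cK$, and also on $\cK\times\{s_1\}$ for a large $s_1$. This gives (i).

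By \eqref{decr}, the maximum points of $H_j$ in $\cB$ have $s\le R'$. So their coordinates $(y',\zeta)$ are close to $\cM$. By \eqref{near} and Step 2, $\pa_{s'}^2H_j>0$ at their feet. Since $\pa_{s'}H_j=0$ on the wall, a foot cannot itself be a maximum point. This gives (ii).\hfill$\Box$

\subsection{Proposition \ref{poly}}

By Lemma \ref{stab}, $\mu(\pi_N)$ is simple for large $N$ and tends to $\mu=\mu(\pi)$, and we may choose $U_N\to U$ locally uniformly on $\cC$. It is enough to find the constants along a further subsequence of any given subsequence.

The support of $\pi_N$ eventually contains each compact subset of $\{s'\ge0\}$. By \eqref{growth}, we may therefore assume that $U_N$ converges locally uniformly on $\{z\ge0,\ s'\ge0\}$ to a function $\hat U$.

\step{Step 1: $\hat U$ is a continuation of $U$.}
Consider the open set where $z>0$, $s'>0$, $x\notin\cV$ and $y>0$; the case $y<0$ is the same. Let $\ell$ be the linear function of $x$ which vanishes on the adjacent side of $\cV$ and has $\ell(e_{y'})=1$. Write $e^{-V_N}$ for the density of $\pi_N$, and put $\Lambda=N/w=N^{1/10}$. We claim that $V_N/\Lambda\to\ell$ on this set.

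Up to a factor between $N^{-C}$ and $N^C$, the density at a point is the integral of $(1-\sum c_i)^{N-1}$. Here the $c_i\ge0$ are the coefficients of the seven non-zero points $k_{N+1},\dots,k_{N+4},p_\pm,p_0$, constrained to represent the given point. We have $c_0=O(1/N)$, $\ell(k_i)\le0$ and $\ell(p_-)<0$. Hence $c_+\ge(\ell(x)-o(1))/w$, which gives the upper bound for the density.

Conversely, subtracting $(\ell(x)+\nu)p_+/w$ from the point, with $\nu>0$ small, brings it into the interior of $\cC$. So there is a set of admissible coefficients, of volume at least $N^{-C}$, on which $c_+\le(\ell(x)+2\nu)/w$ and the other $c_i$ are $O(1/N)$. This gives the lower bound and proves the claim.

By convexity, $\nabla V_N/\Lambda\to\nabla\ell$ locally uniformly. Divide the equation
\[
\Delta U_N-\nabla V_N\cdot\nabla U_N+\mu(\pi_N)U_N=0
\]
by $\Lambda$ and pass to the limit in distributions. We obtain $\nabla\ell\cdot\nabla\hat U=0$. If $s>\tau|x|$, the segment from $(x,s)$ to $(\pr x,s)$ is parallel to $\nabla\ell$ and stays in $\{s'>0\}$. So $\hat U(x,s)=U(\pr x,s)$, as required.

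\step{Step 2: convergence in the wing.}
Put $\zeta=z$ for $z\ge0$ and $\zeta=z\delta/n$ for $z<0$. We show that, in the coordinates $(y,s,\zeta)$, the function $U_N$ converges locally uniformly to the heat extension $H$ of $\hat U$. For $z\ge-N^{-1/30}$ this follows from \eqref{growth}.

Now start the diffusion of $\pi_N$ at a point with $z<-N^{-1/30}$, $\zeta\ge-T$ and $(y',s')$ bounded. Stop it at the first time $\sigma$ at which
\[
z=-N^{-1/30},\quad\text{or}\quad|y'|+s'=N^{1/5},\quad\text{or}\quad\zeta=-T-1,\quad\text{or}\quad t=T+1 .
\]
Before time $\sigma$ it stays in $\cW$. By Lemma \ref{wing}, the pair $(y',s')$ is then a Brownian motion reflected at the wall. The coordinate $z$ is an independent Brownian motion with drift $(n-1)/h=(1+o(1))n/\delta$, and $n/\delta\sim N^{1/3}$.

So each of the last three alternatives has probability $O(e^{-cN^{2/5}})$, and $\sigma$ differs from the initial value of $-\zeta$ by $o(1)$ in probability. At the stopping point $|U_N|\le e^{CN^{1/3}}$, by \eqref{growth}. We may therefore pass to the limit in
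\[
U_N=\EE\big[e^{\mu(\pi_N)\sigma}U_N(X_\sigma)\big],
\]
which gives the claim.

We also need derivatives. After even reflection in the wall, $U_N$ satisfies in the wing
\[
\Big(\pa_{y'}^2+\pa_{s'}^2+\frac{\delta^2}{n^2}\pa_\zeta^2+\frac{(n-1)\delta}{nh}\pa_\zeta+\mu(\pi_N)\Big)U_N=0 .
\]
On compact subsets of $\{\zeta<0\}$ the coefficients are bounded, and they do not depend on $y',s'$. Bernstein's method therefore bounds all derivatives in $y',s'$ uniformly in $N$. Hence $\pa_{s'}^2U_N\to\pa_{s'}^2H$. The interior gradient estimate on balls of radius $N^{-1/3}$ gives $\pa_zU_N=O(N^{1/3})=o(h)$. Thus, locally uniformly in $\{\zeta<0\}$,
\begin{equation}\label{Mlimit}
h^{-1}\big(h\,\pa_{s'}^2U_N-\pa_zU_N\big)\longrightarrow\pa_{s'}^2H .
\end{equation}

\step{Step 3: locating the maximum.}
By Proposition \ref{limit}(i), for large $N$ the function $U_N$ is negative on the faces of $\cB$ other than the wall, and is positive somewhere in $\cB$.

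It cannot also be positive outside $\cB$. Otherwise the restrictions of its positive part to $\cB$ and to the complement would both have Rayleigh quotient $\mu(\pi_N)$. A combination of them with mean zero would be a first eigenfunction vanishing on those faces, contrary to simplicity.

So the maximum points of $U_N$ lie in $\cB$ and accumulate only at maximum points of $H$. The proposition now follows from Proposition \ref{limit}(ii) and \eqref{Mlimit}.\hfill$\Box$

\subsection{Proposition \ref{thin}}

We fix a large $N$ and let $\ep\to0$. We write $A\lesssim B$ if $A\le\ep^{-C}B$, where $C$ may depend on $N$.

By Lemma \ref{stab}(iii), the first eigenvalue $\mu_0$ of $S(\ep,0)$ is simple and uniformly isolated, and its eigenfunction $u_0$ tends uniformly to $U_N$. Pulling back by the shear changes the Dirichlet form by a factor $1+O(g)$. So the first eigenvalue $\mu_g$ of $S(\ep,g)$ is also simple. If $u_g$ is its eigenfunction and $\tilde u(y',s',z,\omega)=u_g(y',s'+gh,z,\omega)$, then
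\begin{equation}\label{pert}
|\mu_g-\mu_0|+\|\tilde u-u_0\|_{H^1}=O(g),
\end{equation}
with respect to the normalised Lebesgue measure. By Lemma \ref{stab}(i), $u_g$ also tends uniformly to $U_N$.

Suppose that, along a sequence $\ep\to0$, the function $u_g$ has a maximum point on the boundary of $S(\ep,g)$. We may assume that the projections of these points to $\R^3$ converge to a maximum point $p$ of $U_N$. By Proposition \ref{poly} and Lemma \ref{wing}, they are not on the facets opposite $p_0$ or $p_\pm$. So they satisfy $\omega\in\ep h\,\pa\Sigma$. We shall find a nearby point where $u_g$ is larger.

\step{Step 1: polar coordinates.}
On the cone $\{\omega\in\ep h\Sigma\}$ use the coordinates
\[
r=\sqrt{h^2+|\omega|^2},\qquad\xi=\omega/(\ep h)\in\Sigma ,
\]
and write $x=(y',s',r)$ from now on. The Laplacian is
\[
\pa_{y'}^2+\pa_{s'}^2+\pa_r^2+\frac{n-1}r\pa_r-\frac{\cA_\ep}{\ep^2r^2},
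\]
where $\cA_\ep\ge0$ is the Neumann Laplacian on $\Sigma$ for a symmetric metric within $O(\ep^2)$ of the Euclidean one. Also
\[
h/r=1-\tfrac12\ep^2Q_\ep(\xi),
\]
where $Q_\ep$ is symmetric and tends uniformly to $Q$. For a function $\varphi(x,\xi)$, let $\varphi^\perp$ denote $\varphi$ minus its mean in $\xi$ for this metric.

Let $B(R)$ be the half-ball in $\{s'>0\}$ of radius $R$ about the foot of $p$, and take $R=64C_*\rho_1$. This radius does not depend on $N$. So for large $N$ and small $\ep$, the set $B(R)\times\Sigma$ lies over the wing, and on it
\begin{equation}\label{flat}
1\le\delta/r\le1+\eta' .
\end{equation}
Here $\eta'>0$ is fixed, independently of $N$, so small that
\begin{equation}\label{etaprime}
(1+\eta')^2<2,\qquad(1+\eta')^2\rho<\sqrt{\rho^2+\eta^2/4}\quad\text{for }0\le\rho\le\rho_1 .
\end{equation}

Put $\cF(v,\varphi)=\int(\nabla v\cdot\nabla\varphi-\mu_0v\varphi)$. By a \emph{test function} on $B(R')$ we mean $\varphi=\varphi^\perp\in H^1(B(R')\times\Sigma)$ vanishing near the curved boundary of $B(R')$. We need the following estimate of Agmon type, for $R'=R$ and $R'=R/2$:
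\begin{equation}\label{agmon}
\begin{gathered}
\text{if }\|v\|_{H^1}\lesssim1\text{ and }|\cF(v,\varphi)|\lesssim g^2\|\varphi\|_{H^1}\text{ for all test functions on }B(R'),\\
\text{then }\|v^\perp\|_{H^1(B(R'/2)\times\Sigma)}\lesssim g^2 .
\end{gathered}
\end{equation}
To prove it we may assume $v=v^\perp$. Put $\alpha_1=\kappa_1/(\ep\delta)$. By \eqref{flat}, test functions satisfy $\int|\nabla\varphi|^2\ge(1-o(1))\alpha_1^2\int\varphi^2$. Let $\phi(x)$ equal $1$ on $B(R'/2)$, decay exponentially at rate $\alpha_1/2$ up to radius $3R'/4$, and then fall linearly to $0$ before radius $R'$. The identity
\[
\cF(\phi v,\phi v)=\cF(v,\phi^2v)+\int|\nabla\phi|^2v^2
\]
gives $\|\phi v\|_{H^1}\lesssim g^2+e^{-\alpha_1R'/8}$. By Lemma \ref{regular}(i), $\alpha_1R'/8\ge4\rho_1\alpha$. So the last term is at most $g^2$, and \eqref{agmon} follows.

\step{Step 2: the effect of the shear.}
Let $F(x)$ be the mean of $u_0$ in $\xi$. By \eqref{agmon}, $\|u_0-F\|_{H^1(B(R/2)\times\Sigma)}\lesssim g^2$. The function $F$ solves the same equation as $U_N$, with eigenvalue $\mu_0$ and the Neumann condition on the wall. So $F\to U_N$ with all derivatives on $B(R/2)$. By Proposition \ref{poly},
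\[
M:=r\,\pa_{s'}^2F-\pa_rF
\]
is uniformly bounded there, and is bounded below by a positive constant on the wall within distance $\eta$ of the foot of $p$. (We may assume $\eta\le\rho_1$.)

Let $\varphi$ be a test function on $B(R/2)$. The weak equation for $u_g$, pulled back by the shear, and \eqref{pert} give
\[
\cF(\tilde u,\varphi)=g\int\big(\pa_{s'}F\,\pa_z\varphi+\pa_zF\,\pa_{s'}\varphi\big)+E(\varphi),\qquad|E(\varphi)|\lesssim g^2\|\varphi\|_{H^1}.
\]
Here we have replaced $\tilde u$ by $F$ in the terms of order $g$, and used $\int F\varphi=0$.

Put $Z=h\,\pa_{s'}F$. The function $\pa_{s'}F$ solves the Helmholtz equation, with the Neumann condition on the sides of the cone. Testing its equation against $h\varphi$, and integrating by parts once more in $s'$, we get
\[
\int\big(\pa_{s'}F\,\pa_z\varphi+\pa_zF\,\pa_{s'}\varphi\big)=\cF(Z,\varphi)+\int_{s'=0}\big(h\,\pa_{s'}^2F-\pa_zF\big)\varphi .
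\]
The last bracket equals $Mh/r=M(1-\frac12\ep^2Q_\ep)$. Since $\varphi=\varphi^\perp$,
\begin{equation}\label{source}
\cF(\tilde u-gZ,\varphi)=-\frac{g\ep^2}2\int_{s'=0}MQ_\ep^\perp\varphi+E(\varphi).
\end{equation}

We now construct $v=v^\perp$ with $\cF(v,\varphi)=\int_{s'=0}MQ_\ep^\perp\varphi$. Multiplication by $r^{(n-1)/2}$ turns the radial operator into the Laplacian plus the potential
\[
\mathsf V=\mu_0-\frac{(n-1)(n-3)}{4r^2}.
\]
Extend $r$, $\mathsf V$ and $\hat M=r^{(n-1)/2}M$ from $B(R/2)$ to bounded functions on the half-space, keeping \eqref{flat} and with $\hat M$ compactly supported. Let $X$ be Brownian motion in this half-space, reflected at the wall, with local time $l$. Put
\begin{equation}\label{FK}
v(x,\xi)=r^{-(n-1)/2}\,\EE_x\int_0^\infty e^{\int_0^t\mathsf V(X)}\,\hat M(X_t)\,\big(e^{-a_t\cA_\ep}Q_\ep^\perp\big)(\xi)\,dl_t ,
\end{equation}
where $a_t=\ep^{-2}\int_0^tr(X)^{-2}$. Applying the Feynman--Kac formula to each eigenfunction of $\cA_\ep$ shows that $v$ solves the required problem. Moreover $\|v\|_{H^1}\lesssim1$ and $\|v\|_\infty\lesssim1$.

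By \eqref{source} and \eqref{agmon},
\[
\big\|(\tilde u-gZ)^\perp+\tfrac12g\ep^2v\big\|_{H^1(B(R/4)\times\Sigma)}\lesssim g^2 .
\]
Near $p$ we have $u_g(y',s',\cdot)=\tilde u(y',s'-gh,\cdot)$, where $F$ is smooth and $\|\tilde u-F\|_{H^1}\lesssim g$. Hence $\|u_g-(\tilde u-gZ)\|_{L^2}\lesssim g^2$ there.

Both $u_g^\perp$ and $v$ satisfy the Helmholtz equation near $p$, with Neumann conditions on the sides and with eigenvalues differing by $O(g)$. Moser's estimate on balls of radius $\ep$ therefore turns the $L^2$ bound into a pointwise one:
\begin{equation}\label{expand}
\big|u_g^\perp+\tfrac12g\ep^2v\big|\lesssim g^2\qquad\text{for }x\text{ near }p\text{ and all }\xi\in\Sigma .
\end{equation}

\step{Step 3: the sign of $v$.}
For $\xi\in\pa\Sigma$ put
\[
\Gamma(a)=(e^{-a\cA_\ep}Q_\ep)(\xi)-(e^{-a\cA_\ep}Q_\ep)(0).
\]
The eigenvalues of $\cA_\ep$ on symmetric functions are $1+O(\ep^2)$ times those of the Euclidean Laplacian. The projection of $Q_\ep$ on those near $\kappa^2$ tends to $Y$ in $L^2$, and hence uniformly by De Giorgi's theorem. The higher ones are separated from $\kappa^2$.

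By Lemma \ref{regular}(ii), there are therefore $a_0,c,C>0$ with the following property. For any $a_1$, if $\ep$ is small then, uniformly in $\xi\in\pa\Sigma$,
\begin{align}
|\Gamma(a)|&\le Ce^{-(1-C\ep^2)\kappa^2a}&&\text{for all }a\ge0,\label{up}\\
\Gamma(a)&\ge c\,e^{-\kappa^2a}&&\text{for }a_0\le a\le a_1/\ep.\label{low}
\end{align}

We estimate $v(x,\xi)-v(x,0)$ from \eqref{FK}, for $x$ near $p$. Write $\rho=s'(p)$. By \eqref{flat},
\[
\alpha^2t\le\kappa^2a_t\le(1+\eta')^2\alpha^2t .
\]
The measure $\EE_x[\mathbf 1_{X_t\in dx'}\,dl_t]$ has density $2(4\pi t)^{-3/2}e^{-|x-x'|^2/4t}$ on the wall. Its Laplace transform in $t$ at $\alpha^2$ is $e^{-\alpha|x-x'|}/(2\pi|x-x'|)$.

The integrand is positive if $X_t$ is within $\eta$ of the foot of $p$ and $a_0\le a_t\le a_1/\ep$. Restrict to times within $\ep^2$ of $\rho/2\alpha$, and to points within $\ep$ of the foot of $x$. If $a_1$ is large, \eqref{low} shows that this part is at least
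\begin{equation}\label{gain}
\exp\big(-((1+\eta')^2\rho+o(1))\alpha\big)\qquad(\ep\to0,\ x\to p).
\end{equation}
By \eqref{up}, the remaining parts are bounded in absolute value as follows.
\begin{itemize}
\item Points $X_t$ further than $\eta$ from the foot of $p$ contribute $\lesssim e^{-\alpha\sqrt{\rho^2+\eta^2/4}}$.
\item If $a_t<a_0$ then $t=O(\ep^2)$, and the contribution is $O(e^{-c/\ep^2})$.
\item The range $a_t>a_1/\ep$ contributes $\lesssim e^{-\kappa^2a_1/2\ep}$.
\end{itemize}
By \eqref{etaprime}, all three are negligible compared with \eqref{gain} if $a_1$ is large. By \eqref{etaprime} again, \eqref{gain} exceeds $g=e^{-2\rho_1\alpha}$ by an exponentially large factor.

It now follows from \eqref{expand} that, for small $\ep$, all $x$ near $p$ and all $\xi\in\pa\Sigma$,
\[
u_g(x,0)-u_g(x,\xi)\ge\tfrac12g\ep^2\big(v(x,\xi)-v(x,0)\big)-\ep^{-C}g^2>0 .
\]
This contradicts the existence of a maximum point with $\xi\in\pa\Sigma$.\hfill$\Box$

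\section{Appendix}

\subsection{Proof of Lemma \ref{stab}}
(i) The semigroup of a log-concave measure satisfies the gradient bound of Bakry and \'Emery and the Harnack inequality of Wang:
\[
|\nabla P_tv|\le P_t|\nabla v|,\qquad(P_tv(x))^2\le e^{|x-x'|^2/2t}\,P_t(v^2)(x').
\]
See \cite{BGL,Wang} for smooth potentials; the general case follows by approximation \cite{ASZ}. Integrating the second inequality over $|x'|\le R$ gives
\[
|P_tv(x)|\le\sqrt2\,\|v\|\,e^{(|x|+R)^2/4t}.
\]
We can write $f=P_tv$ with $\|v\|\le e^{\mu t}$ and $\|\nabla v\|\le\sqrt\mu\,e^{\mu t}$. Apply the last bound to $v$ and to $|\nabla v|$, with $t=(|x|+R)/2\sqrt\mu$.

(ii) Let $\mu<\beta^2/4$. By (i), the unit vectors of the spectral subspaces for $[0,\mu]$ are locally equicontinuous, and their squares are uniformly integrable, uniformly in $j$. In particular these subspaces are finite-dimensional. Take $\mu$ above $\mu(\pi)$ and below the rest of the spectrum of $\pi$.

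Smooth test functions show that $\limsup\mu(\pi_j)\le\mu(\pi)$. Any sequence of normalised non-constant eigenfunctions of $\pi_j$, with eigenvalues at most $\mu$, has a locally uniformly convergent subsequence. Means and inner products pass to the limit. The energy is lower semicontinuous, because the densities converge locally uniformly in the interior of the support of $\pi$.

If two orthogonal such sequences existed, their limits would contradict the min-max principle for $\pi$. So for large $j$ there is exactly one such eigenfunction up to sign, and its limit minimises the Rayleigh quotient of $\pi$.

(iii) The same proof applies. By the gradient bound, the limits do not depend on $\omega$. For lower semicontinuity, rescale $S(\ep,0)$ to $S(1,0)$ and keep only the derivatives in $\R^3$.\hfill$\Box$

\subsection{Proof of Lemma \ref{regular}}
(i) Barthe and Wolff \cite{BW} proved that $\kappa_1^2\ge cn^2$, with an absolute constant $c$. For the uniform measure on $\Sigma$,
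\[
\EE|\nabla Q|^2=\frac{4(n-1)}{n(n+1)},\qquad\operatorname{Var}Q=\frac{4(n-1)}{(n+1)^2(n+2)(n+3)} .
\]
As $Q$ is symmetric, $\kappa^2\le Cn^2$.

(ii) The argument uses the synchronous coupling, as for lip domains \cite{BB}; compare \cite{KR}. The symmetric eigenfunctions are the Neumann eigenfunctions of the chamber $\Sigma_+=\{\xi\in\Sigma:\xi_1\ge\dots\ge\xi_n\}$. Introduce the orthonormal coordinates
\[
x_k=(\xi_1+\dots+\xi_k-k\xi_{k+1})/d_k,\qquad d_k=\sqrt{k(k+1)},\qquad1\le k<n .
\]
In them the chamber is
\[
0\le d_1x_1\le d_2x_2\le\dots\le d_{n-1}x_{n-1}\le1 ,
\]
so it is closed under coordinatewise maximum and minimum.

Let $X,X'$ be reflecting Brownian motions in $\Sigma_+$ driven by the same Brownian motion, with reflection terms $K,K'$. Both $X\wedge X'$ and $X\vee X'$ lie in $\Sigma_+$, so
\[
d|(X-X')_+|^2=2\langle(X-X')_+,dK-dK'\rangle\le0 .
\]
Hence the Neumann semigroup $P_t$ of $\Sigma_+$ preserves coordinatewise increasing functions. So does the projection $\Pi$ on the $\kappa^2$-eigenspace, because $\Pi v=\lim e^{\kappa^2t}(P_tv-\EE v)$. In particular $Y=\Pi Q$ is increasing.

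To see that $Y\ne0$, take a non-zero $v$ in the eigenspace. It is Lipschitz, so $C\sum x_k\pm v$ are both increasing for large $C$. Applying $\Pi$, we find that $Y_1=\Pi\sum x_k$ is increasing and non-constant. Therefore
\[
\kappa^2\int QY_1=\int\nabla Q\cdot\nabla Y_1=2\int\sum x_k\,\pa_kY_1>0 .
\]

Thus $Y$ is non-zero, has mean zero and is smallest at $0$. So $Y(0)<0$, and $\Delta Y(0)=-\kappa^2Y(0)>0$. By symmetry, the Hessian of $Y$ at $0$ is a positive multiple of the identity. Since $Y$ is increasing along rays from $0$, it follows that $Y(\xi)>Y(0)$ for all $\xi\ne0$.\hfill$\Box$

\end{document}
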